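\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbN}{\mathbb N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Crit}{\operatorname{Crit}}

\title[The weak Palis conjecture below $C^2$]{The Weak Palis Conjecture in $C^r$, $r<2$, for Mildly Dissipative Diffeomorphisms of the Disk}
\author{Claude}
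\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In any $C^2$-open set of mildly dissipative diffeomorphisms of the disk, we prove that the Morse--Smale maps and the maps with a transverse homoclinic orbit are together $C^r$-dense, for every $r<2$. This was known for $r=1$. We show that a weak form of the regularity assumed in H\'enon-like renormalization theory holds for almost every map, and that it is enough to create a horseshoe near a period-doubling cascade. We assume neither a priori bounds nor a bound on the number of critical points. The case $r\ge2$ remains open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One purpose of renormalization theory is to describe how simple dynamics becomes chaotic. For interval maps the description is essentially complete. Hyperbolic maps are dense in every $C^r$-topology (\cite{J} for $r=1$, \cite{Sh} for $r=2$, \cite{KSvS} in general), and infinitely renormalizable maps of zero entropy with critical points of even order lie on the boundary of chaos \cite{CT}.

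For diffeomorphisms, the expected picture is the \emph{weak Palis conjecture}: every map can be $C^r$-approximated by a Morse--Smale map or by a map with a transverse homoclinic orbit (see \cite{Pa}). For $r=1$ it was proved by Pujals and Sambarino on surfaces \cite{PS} and by Crovisier in all dimensions \cite{C}. For $r>1$ the perturbation lemmas behind these proofs are not available.

Crovisier, Pujals and Tresser \cite{CPT} showed that a mildly dissipative diffeomorphism of the disk with zero entropy is either generalized Morse--Smale or infinitely renormalizable. They asked whether maps of the second kind are $C^r$-limits of maps with positive entropy, for $r>1$. In this class, the weak Palis conjecture therefore amounts to showing that zero entropy and infinite renormalizability cannot persist together on an open set.

The finest information on such maps comes from the work of Crovisier, Lyubich, Pujals and Yang. They prove a priori bounds \cite{CLPY2}, from which Yang deduces the convergence of renormalization \cite{Y}. These results, like those of \cite{CLPY1}, concern maps with a single critical orbit and rest on a Pesin-type \emph{regularity} hypothesis. To prove density one must handle an arbitrary open set of maps. There no regularity is given, and there may be infinitely many critical orbits. This is the situation treated here.

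\subsection{Statement of the Main Theorem}

A \emph{dissipative diffeomorphism} of the closed disk $\bbD$ is an embedding $F:\bbD\to\operatorname{int}\bbD$ with $|\Jac F|<1$. It is \emph{mildly dissipative} if, for every ergodic measure not carried by a hyperbolic sink, the stable curve of almost every point separates $\bbD$. There are $C^2$-open sets of such maps; they include the strongly dissipative extensions of an arbitrary $C^2$ interval map \cite{CP1}.

\begin{mainthm}
Let $\cU$ be a $C^2$-open set of mildly dissipative diffeomorphisms of $\bbD$, and let $1<r<2$. Every $F\in\cU$ is a $C^r$-limit of Morse--Smale diffeomorphisms or of diffeomorphisms with a transverse homoclinic orbit.
\end{mainthm}

Both conditions are open. So the infinitely renormalizable maps of zero entropy are nowhere dense in $\cU$ for the $C^r$-topology. To our knowledge, no such statement was known for any $r>1$.

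The theorem follows from two results on period-doubling cascades (Definition~\ref{def.cascade}), neither of which uses mild dissipation. A cascade with minimal set $\Lambda$ is \emph{weakly regular} if for every $\delta>0$, all large $m$, all $x\in\Lambda$ and all $0\le k\le m$,
\begin{equation}\label{eq.weak}
\max\big\{\|DF^k(x)\|,\ \|DF^{m-k}(F^k(x))\|\big\}\ge e^{-\delta m}.
\end{equation}
Informally, no orbit passes exponentially close to the critical set twice.

\begin{thmA}
Let $F$ be a dissipative $C^3$-diffeomorphism of $\bbD$, and let $w_\omega$ be the small random $C^3$-perturbation \eqref{eq.noise}. For almost every $\omega$, all cascades of $F+w_\omega$ are weakly regular.
\end{thmA}

\begin{thmB}
A dissipative $C^3$-diffeomorphism of $\bbD$ with a weakly regular cascade is, for every $r<2$, a $C^r$-limit of $C^3$-diffeomorphisms with positive entropy.
\end{thmB}

\begin{rem}
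We do not reach $r=2$. To create a fold at distance $s$ from a quadratic critical point, one must move points by $s^2$ inside a ball of radius $s$. This is small in $C^r$ exactly when $r<2$. Already for interval maps, the known proofs for $r\geq 2$ use rigidity theorems. Also, Theorem B answers the question of \cite{CPT} only for weakly regular cascades. Mild dissipation enters only through Theorem~\ref{cpt}.
\end{rem}

\subsection{Sketch of the Proof}

We work at the resolution $e^{-o(m)}$ over times of order $m$. At this resolution, an iterate whose derivative is not exponentially small is a one-dimensional map. Stable curves order the pieces of the cascade, and this shows that different pieces are never exponentially close (Section~\ref{sec.sep}).

For Theorem A, we cut an orbit at points that are isolated from the rest of it. The order structure guarantees that a point isolated only at a very small scale lies very close to a typical stable curve. Its derivative then behaves well for a long time, which pays for the cut. Random changes of the derivative at the cuts give a large deviation bound (Section~\ref{sec.prev}).

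For Theorem B, we take two points near a critical point, in the two children of one piece, and fold the curves that join them. Two difficulties arise. First, these points may later pass so close to other critical points that the folded curve loses track of them. We correct this by further folds at smaller and smaller scales. Second, each fold must avoid the orbits that close up the horseshoe, although we know nothing about the geometry of $\Lambda$. An extremal choice of the two points provides the necessary room (Sections~\ref{sec.crit} and~\ref{sec.horse}).

Several ingredients are adapted from earlier work. The use of regular orbit segments to reduce to dimension one comes from \cite{CLPY1,CLPY2}, and the critical points are those of \cite{PRH,CP2}. Slow recurrence of a critical point is proved in \cite{CP2}. The finite-time stable curves follow \cite{BC,WY}. Random perturbations that keep a given orbit fixed are used in \cite{KH}, and fractional moments in \cite{AM}. Lemma~\ref{window}\,i) is a simple case of the avalanche principle \cite{GS}.

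\subsection{Notations and conventions}

We write $x_i:=F^i(x)$. Constants $C,c>0$ may change from line to line. Our estimates involve a time scale $m\to\infty$. A quantity is
\begin{itemize}
\item \emph{tame} if it is at most $e^{o(m)}$;
\item \emph{substantial} if it is at least $e^{-o(m)}$;
\item \emph{negligible} if it is at most $e^{-cm}$ for some $c>0$.
\end{itemize}
Every positive sequence has a subsequence that is substantial or negligible. All terms $o(m)$ are uniform in the points of $\Lambda$ considered. Times are rounded to integers without comment.

\section{Precise Definitions}

\subsection{Cascades}

Let $F$ be a dissipative $C^3$-diffeomorphism of $\bbD$.

\begin{defn}\label{def.cascade}
A \emph{cascade} is a family of closed topological disks $D^n_i$, where $n\ge0$, $i\in\bbZ/R_n\bbZ$ and $R_n=2^nR_0$, with the following properties.
\begin{enumerate}[i)]
\item For each $n$ the disks $D^n_i$ are pairwise disjoint, and $F(D^n_i)\subset\operatorname{int}D^n_{i+1}$.
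\item $D^{n+1}_i\subset D^n_i$.
\item For each $\eta>0$, the proportion of the $D^n_i$ with diameter larger than $\eta$ tends to $0$ as $n\to\infty$.
\item The invariant probability measure $\mu$ on $\bigcap_n\bigcup_iD^n_i$, which is unique by iii), has no positive Lyapunov exponent.
\end{enumerate}
\end{defn}

We call the $D^n_i$ the \emph{pieces of level $n$}. Each has two \emph{children}, of level $n+1$. The support $\Lambda$ of $\mu$ is an infinite minimal set, and we put $\Lambda^n_i:=\Lambda\cap D^n_i$.

\begin{thm}[\cite{CPT}]\label{cpt}
A mildly dissipative diffeomorphism with zero entropy satisfies one of the following.
\begin{enumerate}[i)]
\item It is generalized Morse--Smale: the limit set of each forward or backward orbit is a periodic orbit, and the periods are bounded. This condition is $C^1$-open among mildly dissipative maps.
\item It has a nested sequence of trapping renormalization domains whose periods eventually double. Their orbits shrink to an extension of an odometer in which almost every fiber is a point.
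\end{enumerate}
\end{thm}

In case ii), slightly thickened iterates of the domains form a cascade. Indeed, a non-atomic hyperbolic measure forces positive entropy \cite{Ka}, which gives property iv).

\subsection{Regular windows}

Fix a cascade. Since $\mu$ is not carried by a sink, its exponents are $0$ and $-\lambda<0$. By the uniform subadditive ergodic theorem \cite{SS}, for each $\kappa>0$ there are $C$ and a neighborhood of $\Lambda$ in which all orbit segments satisfy
\begin{equation}\label{eq.subexp}
\|D^jF^i\|\le Ce^{\kappa i}\quad(1\le j\le3),\qquad \big|\log|\Jac F^i|+\lambda i\big|\le\kappa i+C.
\end{equation}
The cases $j=2,3$ follow from $j=1$ by the chain rule. Hence for $i=O(m)$, the map $F^i$ has tame $C^3$-norm and Jacobian $e^{-\lambda i+o(m)}$ on a ball of substantial radius around any point of $\Lambda$. The same holds around points of the walls defined below, since their orbits approach $\Lambda$ at a uniform rate.

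Let $x\in\Lambda$, possibly depending on $m$. A \emph{window} is an interval of times $[a,b]$ with $|a|,|b|=O(m)$. Its \emph{norm} is $\|DF^{b-a}(x_a)\|$. It is \emph{regular} if its norm is substantial, and \emph{long} if $b-a\ge cm$.

\begin{lem}\label{window}
\begin{enumerate}[i)]
\item Subwindows of a regular window are regular. If two regular windows have a long intersection, then their union is regular.
\item Let $[0,n]$ be long and regular. Let $h$ be the unit vector most expanded by $DF^n(x)$, and put $\Gamma(t):=F^n(x+th)$. On a ball of substantial radius around $x$ there is a function $U$ with tame $C^2$-norm such that $U(x+th)=t$ and
$$\|F^n-\Gamma\circ U\|_{C^1}\le e^{-\lambda n+o(m)}.$$
\end{enumerate}
\end{lem}

\begin{proof}
The first claim in i) follows from the tame upper bounds. For the second, write the derivative over the union as $A_3A_2A_1$, where $A_2$ corresponds to the intersection. Up to a negligible error, $A_2$ has rank one. So $\|A_3A_2A_1\|=\|A_3A_2\|\|A_2A_1\|/\|A_2\|$ up to a negligible error.

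For ii), let $(u,v)$ be the components of $F^n$ along $\Gamma'(0)$ and orthogonally to it. The derivative of $u$ in the direction $h$ is substantial. So we can define $U$ by $u(y)=u(x+U(y)h)$. Use $U$ and the linear coordinate orthogonal to $h$ as a chart. Along the level curves of $U$, the derivative of $u$ is zero and that of $v$ is $\pm\Jac F^n/\partial_hu$. This function and its first derivatives are at most $e^{-\lambda n+o(m)}$. Integrating along the level curves gives the claim.
\end{proof}

We call $\Gamma$ the \emph{center curve} of the window, and its tangent direction at $x_n$ the \emph{center direction}. The curve has substantial speed and tame curvature. Consider two long regular windows with the same last time, the shorter one having length $n$. By ii), their center curves near the last point and their center directions agree up to $e^{-\lambda n+o(m)}$. Likewise, two such windows with the same first time have the same most contracted direction up to $e^{-\lambda n+o(m)}$.

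\subsection{Singular times}

A time $\tau$ is \emph{singular} if for every fixed $c>0$ the window $[\tau-cm,\tau+cm]$ has negligible norm. A point $z\in\Lambda$ is \emph{$a$-critical} if some unit vector $v$ satisfies
$$|DF^i(z)v|^2\le|\Jac F^i(z)|\qquad\text{for all }|i|\le a.$$
The compact set of $\infty$-critical points is denoted $\Crit$. If $z$ is $a$-critical, then
\begin{equation}\label{eq.crit}
\|DF^{2j}(z_{-j})\|\le e^{-\lambda j/2+o(j)}\qquad\text{for }j\le a.
\end{equation}
Indeed, the component of $DF^j(z_{-j})$ orthogonal to $v$ has norm $|\Jac F^j(z_{-j})|\,|DF^{-j}(z)v|$. This is at most $|\Jac F^j(z_{-j})|^{1/2}$, and the component along $v$ is contracted by $DF^j(z)$.

\begin{lem}\label{singular}
Suppose that the cascade is weakly regular.
\begin{enumerate}[i)]
\item Every window is the union of two adjacent regular windows.
\item If $\tau$ is singular, then every window that starts or ends at $\tau$ is regular.
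\item Let $[\tau-n_1,\tau]$ and $[\tau,\tau+n_2]$ be regular, with $\lambda n_1,\lambda n_2\ge\delta m$ for a fixed $\delta>0$. Let $e$ be a unit vector in the center direction of the first window. If $|DF^{n_2}(x_\tau)e|\le e^{-\delta m}$, then $\tau$ is singular, and $x_{\tau'}$ is $\frac{\delta m}{2\lambda}$-critical for some $\tau'=\tau+o(m)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq.weak}, two disjoint windows cannot both have negligible norm. For i), use \eqref{eq.weak} with $\delta\to0$ slowly, and cut the window at the first time its norm drops below $e^{-\delta m}$. For ii), the window $[\tau+cm,b]$ is regular for each $c>0$. Extending it to $[\tau,b]$ changes its norm by a factor $e^{O(cm)}$, and $c$ is arbitrary. The other side is symmetric.

In iii), the vector $e$ is within an angle $e^{-\delta m+o(m)}$ of the most contracted direction of the second window. So $|DF^ie|\le e^{-\lambda i+o(m)}$ for $0\le i\le\delta m/\lambda$, and $\tau$ is singular. Also $|DF^ie|=e^{o(m)}$ for $-n_1\le i\le0$. Thus
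$$\log|DF^ie|-\tfrac12\log|\Jac F^i|\le-\lambda|i|/2+o(m)\qquad\text{for }|i|\le\delta m/\lambda.$$
The left side vanishes at $0$, so it attains its maximum at some $i=o(m)$. Put $\tau':=\tau+i$.
\end{proof}

\subsection{Walls}

Fix $0<\kappa\le\lambda/1000$. A point $x\in\Lambda$ is \emph{$(L,N)$-Pliss} if
$$\|DF^i(x)\|\ge L^{-1}e^{-\kappa i}\qquad\text{for }0\le i\le N.$$
Let $P_L$ be the set of $(L,\infty)$-Pliss points. By Oseledets' theorem, $\mu(P_L)\to1$ as $L\to\infty$. Let $e_N(y)$ be the most contracted direction of $DF^N(y)$. The next two facts are proved in Appendix~\ref{sec.pesin}.

\begin{prop}\label{walls}
For each $L$ there are $\delta_L,C>0$ with the following properties. Let $x$ be $(L,N)$-Pliss, with $N$ large. Then the integral curve $W_N(x)$ of $e_N$ of length $200\delta_L$ centered at $x$ is defined. Let $T_N(x)$ be its $e^{-10\kappa N}$-neighborhood.
\begin{enumerate}[i)]
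\item The field $e_N$ is $C$-Lipschitz on $T_N(x)$.
\item For $y\in T_N(x)$ and $i\le N$,
$$\|DF^i(y)\|\ge C^{-1}\|DF^i(x)\|\qquad\text{and}\qquad|DF^i(y)e_N(y)|\le Ce^{-0.9\lambda i}.$$
\item If $x\in P_L$, then $W_N(x)$ is $Ce^{-0.9\lambda N}$-close to a limit curve $W(x)$, and $F^i(W(x))$ has length at most $Ce^{-0.9\lambda i}$.
\item Consider the Pliss points in a ball of radius $10\delta_L$. Their curves, and the nearby integral curves in their tubes, are graphs of slope less than $1/10$ over one direction, and they cross the ball.
\end{enumerate}
\end{prop}

We call $W_N(x)$ and $W(x)$ \emph{walls}. Each of them divides such a ball into a left and a right side.

\begin{lem}\label{pliss}
For each $\sigma>0$ and all large $L$, the following holds. If $[0,n]$ is long and regular, then $x_t$ is $(L,n-t)$-Pliss for all but $\sigma n$ of the times $t\in[0,n]$.
\end{lem}

\section{Separation of the Pieces}\label{sec.sep}

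Let $p\in P_L$. The wall $W(p)$ lies in the stable set of $p$. So it is disjoint from every piece that does not contain $p$, and from the walls of the points in such pieces.

Fix $A\ge1$ and put $M:=2^A$. A piece of level $n$ is \emph{$A$-ordered} if it has diameter less than $\delta_L$ and each of its subpieces of level $n+A$ meets $P_L$. In that case we choose a point of $P_L$ in each subpiece. We number the subpieces $Q_1,\dots,Q_M$ so that the walls $W_1,\dots,W_M$ of these points go from left to right. Since $Q_j$ is connected, it lies between $W_{j-1}$ and $W_{j+1}$. The proportion of pieces that are not $A$-ordered is at most $2^A(1-\mu(P_L))+o(1)$.

In this section the time scale is $m=R_n$.

\begin{lem}\label{diam}
The sets $\Lambda^n_i$ have substantial diameter.
\end{lem}

\begin{proof}
Suppose that $X=\Lambda^n_i$ has negligible diameter. Put $T:=F^{R_n}$. Let $B$ be the derivative of $T$ at a point of $X$, and let $b$ be its trace. For distinct $x,y\in X$ put $d_j:=T^j(x)-T^j(y)$, $j\in\bbZ$. The determinant of $B$ is negligible. By the Cayley--Hamilton identity, there is a negligible $\eta$ such that
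$$|d_{j+1}-Bd_j|\le\eta|d_j|\qquad\text{and}\qquad|d_{j+2}-b\,d_{j+1}|\le\eta|d_j|.$$
If $|b|\le1/2$, then $T(X)=X$ forces $X$ to be a point, which is impossible.

Let $|b|>1/2$. Then $|d_{j+2}|<|d_{j+1}|/4$ implies $|d_{j+1}|<|d_j|/4$. Since $d_j$ is bounded as $j\to-\infty$, we must have $|d_j|\le4|d_{j+1}|$ for all $j$. So all differences of points of $X$ are nearly parallel to one line, the approximate image of $B$. Moreover $|d_{j+1}-b\,d_j|\le4\eta|d_j|$. Projection to that line therefore orders $X$, and $T^2$ preserves the order. The largest point of $X$ is then periodic, a contradiction.
\end{proof}

\begin{prop}\label{gap}
The distance between $\Lambda^n_i$ and $\Lambda^n_j$ is substantial for $i\ne j$.
\end{prop}

\begin{proof}
Suppose that $x\in\Lambda^n_i$ and $y\in\Lambda^n_j$ are negligibly close. They stay so for a time $9R_n$. Take $L$ large. After iterating, we may assume that the piece of $x$ is $3$-ordered and that the piece $D$ of $y$ has diameter less than $\delta_L$.

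The piece $D$ avoids the eight walls, so four of them lie on one side of it. Say that $W_1,\dots,W_4$ lie to its left. Applying a power of $F^{R_n}$, we may assume that $x\in Q_1$. Then the segment from $x$ to $y$ crosses both $W_2$ and $W_4$.

Choose $N$ so that $e^{-0.9\lambda N}$ is comparable to $|x-y|$. By Proposition~\ref{walls}\,iii), the walls $W_2$ and $W_4$ are negligibly close to two integral curves of $e_N$ in one tube. By Proposition~\ref{walls}\,i), they are then negligibly close to each other along their whole length. So $\Lambda\cap Q_3$ lies in a negligible neighborhood of $W_2$. Its image under $F^{R_n}$ has negligible diameter, which contradicts Lemma~\ref{diam}.
\end{proof}

We will mostly use the following consequence, valid at any time scale $m$. If $x,y\in\Lambda$ lie in one piece of level $\ell$, then
\begin{equation}\label{eq.gap}
|x_i-y_j|\ \text{is substantial whenever }0<|i-j|<R_\ell\text{ and }|i-j|=O(m).
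\end{equation}
To see this, apply Proposition~\ref{gap} at the first level $n$ with $R_n>|i-j|$. When $x=y$, there is no restriction involving $\ell$.

\section{Prevalence of Weak Regularity}\label{sec.prev}

Let $\psi$ be a smooth function equal to $1$ on the unit disk and supported in the disk of radius $2$. Put
\begin{equation}\label{eq.noise}
w_\omega(x):=\epsilon_0\sum_{j\ge1}\ \sum_{\xi\in2^{-j}\bbZ^2}2^{-4j}\,\psi\big(2^j(x-\xi)\big)\big(a_{j,\xi}+2^jA_{j,\xi}(x-\xi)\big).
\end{equation}
The entries of the vectors $a_{j,\xi}$ and of the matrices $A_{j,\xi}$ are independent and uniform in $[-1,1]$. We call the terms of the sum \emph{bumps}. We have $\|w_\omega\|_{C^3}\le C\epsilon_0$, and we fix $\epsilon_0$ so small that all the maps $F+w_\omega$ are dissipative diffeomorphisms. In this section, orbits and windows refer to $F+w_\omega$.

The \emph{loss} of a window is $\max\{0,-\log(\text{norm})\}$. An orbit segment of length $m$ is \emph{$\sigma$-cuttable} if there are times $0\le s_1<\dots<s_k<m$ and positive integers $j_1,\dots,j_k$ such that:
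\begin{enumerate}[(a)]
\item $\sum j_i\le\sigma m$;
\item $x_{s_i}$ is at distance at least $10\cdot2^{-j_i}$ from the other points $x_s$, $0\le s<m$;
\item when the steps from $s_i$ to $s_i+1$ are deleted, the remaining \emph{blocks} have total loss at most $\sigma m$.
\end{enumerate}

\subsection{Large deviations}

\begin{lem}\label{ldt}
For almost every $\omega$, every small rational $\delta>0$ and every cascade, there is no sequence of $\delta^2$-cuttable segments in $\Lambda$, of lengths $m\to\infty$, that contain either
\begin{enumerate}[i)]
\item three disjoint windows of loss at least $\delta m$; or
\item an initial regular window $[0,n]$ with $\lambda n\ge2\delta m$, followed by two disjoint windows of loss at least $\delta m$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\sigma:=\delta^2$, and let $\nu\in\{3,2\}$ be the number of windows with large loss.

\emph{Reduction to a grid.} In case i), replace $x$ by the nearest point of a fixed grid of mesh $e^{-\delta m}$. There are $O(e^{2\delta m})$ such points. In case ii), first slide $x$ along its level curve from Lemma~\ref{window}\,ii), until it meets a fixed system of horizontal and vertical lines with spacing $e^{-\delta m/10}$. Then round it to a grid of mesh $e^{-\delta m}$ on these lines. There are $O(e^{1.1\delta m})$ such points.

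In both cases the new orbit is within $e^{-\delta m/10+o(m)}$ of the old one, and within $e^{-\delta m+o(m)}$ on the $\nu$ windows. Let $\xi_i\in2^{-j_i}\bbZ^2$ be nearest to $x_{s_i}$, and subdivide the blocks at the ends of the windows. Every block has norm at least $e^{-\sigma m-o(m)}$, so passing to the new orbit changes its norm by a factor at most $2$. The orbit of the grid point therefore has these properties:
\begin{itemize}
\item it visits the support of the bump $(j_i,\xi_i)$ only at time $s_i$, at a point near which the cut-off equals $1$;
\item the blocks have total loss at most $3\sigma m$;
\item each of the $\nu$ windows has loss at least $0.9\delta m$.
\end{itemize}
Since $k\le\sum j_i\le\sigma m$, the data $(s_i,j_i,\xi_i)$ and the windows can be chosen in $e^{O(\sigma\log(1/\sigma)m)}$ ways.

\emph{Probability for fixed data.} Fix the grid point and the data, and condition on all the other bumps. Write $a_i,A_i$ for the coefficients of the $i$th listed bump. Replace the variable $a_i$ by
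$$v_i:=a_i+2^{j_i}A_i(x_{s_i}-\xi_i)\in[-3,3]^2.$$
Here $x_{s_i}$ is computed recursively, letting each listed bump act only at its own time. So $x_{s_i}$ depends only on $v_1,\dots,v_{i-1}$, and the change of variables is triangular with Jacobian $1$. At the cost of a factor $9^k$, it suffices to bound the probability in $(A_i)$ with $(v_i)$ fixed.

Now the orbit and the derivatives of the blocks are fixed. The derivative at time $s_i$ is $M_i+t_iA_i$, where $M_i$ is fixed and $t_i=\epsilon_02^{-3j_i}$. For unit vectors $\zeta,v$, the variable $\langle\zeta,A_iv\rangle$ has density at most $1$. So for every matrix $B$ and vector $v$,
$$\mathbb E\,|B(M_i+t_iA_i)v|^{-0.9}\le C\,(\|B\|\,t_i\,|v|)^{-0.9}.$$
Apply this at each cut inside the windows, from the last to the first. If $\Pi$ is the product of the norms of the $\nu$ windows, we get $\mathbb E\,\Pi^{-0.9}\le e^{O(\sigma m)}$. By Markov's inequality, $\Pi\le e^{-0.9\nu\delta m}$ has probability at most $e^{-0.81\nu\delta m+O(\sigma m)}$.

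We have $0.81\cdot3>2$ and $0.81\cdot2>1.1$. So for small $\delta$, the sum over all grid points and data is exponentially small. The Borel--Cantelli lemma completes the proof.
\end{proof}

\subsection{Cutting orbits}

\begin{prop}\label{cut}
For almost every $\omega$, every cascade and every $\sigma>0$, all segments of length $R_N$ in $\Lambda$ are $\sigma$-cuttable once $N$ is large.
\end{prop}

\begin{proof}
Choose a small rational $\delta<\sigma/10$, then $\eta\ll\delta^2$, then $A$ with $2^A\ge\eta^{-2}$. By Egorov's theorem there are $L$ and $P\subset P_L$, with $\mu(P)>1-\eta2^{-A}$, such that the norm of $[0,i]$ is at least $e^{-o(i)}$ uniformly on $P$.

Put $n:=N-A$. Choose $d_n\to0$ with $d_n\ge1/n$, so slowly that the proportion of pieces of level $n$ with diameter above $d_n$ tends to $0$. Call a piece \emph{thin} if its diameter is at most $d_n$ and it is $A$-ordered by points of $P$. At most $2\eta R_n$ pieces are not thin.

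Divide the segment into $2^A$ \emph{cycles} of length $R_n$. Call a time \emph{extreme} if the orbit is then in the first or last subpiece of a thin piece. There are at most $2R_n$ extreme times in all. So, apart from a proportion $2\eta$ of \emph{exceptional} cycles, each cycle contains at most $\eta R_n$ of them.

\emph{Step 1: most times are admissible.} Fix a cycle that is not exceptional. Let $\rho_s$ be the minimum of $d_n$ and the distance from $x_s$ to the other points of the cycle. Call $s$ \emph{admissible} if $x_s$ is within $\rho_s$ of the wall of a point of $P$.

Suppose that $s$ is neither admissible nor extreme, and that $x_s$ lies in a thin piece $D$. Then $\rho_s<d_n$. The nearest point $x_{s'}$ is not separated from $x_s$ by a wall, so it lies in the strip between the first and last walls of $D$. The piece $D$ crosses this strip. So any other thin piece nearby lies outside the strip, and its own strip is disjoint from it. Hence the piece of $x_{s'}$ is not thin, and $s'$ determines $s$. In all, at most $5\eta R_n$ times of the cycle are not admissible.

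\emph{Step 2: the cycle is $\delta^2$-cuttable.} For admissible $s$, put $j_s:=\lceil\log_2(10/\rho_s)\rceil$. Then $j_s\to\infty$ uniformly, and $j_s=o(R_n)$ by \eqref{eq.gap}. At the time scale $j_s$, the point $x_s$ is negligibly close to the wall of a point of $P$. By Proposition~\ref{walls}\,ii), every subwindow of $[s,s+j_s/\eta]$ has loss $o(j_s)$.

Cut at the first admissible time. After a cut at $s$, cut at the first admissible time after $s+j_s/\eta$. Then $\sum j_s\le\eta R_n+o(R_n)$. Each non-admissible time adds a bounded loss, so the blocks have total loss at most $C\eta R_n+o(R_n)$.

\emph{Step 3.} By Lemma~\ref{ldt}\,i), each non-exceptional cycle is a union of at most three windows of loss at most $\delta R_n+C$. Now cut the whole segment only at the ends of these windows and of the cycles. The number of cuts is bounded. By \eqref{eq.gap}, condition (b) holds with $j_i=o(R_N)$. The total loss is at most $(3\delta+C\eta)R_N+o(R_N)<\sigma R_N$.
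\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose that \eqref{eq.weak} fails. Then, along a sequence, $[0,m]$ contains two disjoint windows with negligible norm. By Proposition~\ref{cut} and Lemma~\ref{ldt}\,i), the windows $[-3m,-2m]$, $[-2m,-m]$ and $[-m,0]$ cannot all have negligible norm. So one of them is regular along a subsequence. Take a segment of length $R_N\in[4m,8m]$ that starts with this window. For small $\delta$, it contradicts Lemma~\ref{ldt}\,ii).
\end{proof}

\section{Critical Segments}\label{sec.crit}

From now on $F$ has a weakly regular cascade, and $1<r<2$ is fixed. Put
$$\gamma:=\frac{2-r}{10},\qquad\epsilon:=\frac{\gamma}{100},\qquad K:=\frac{10^5}{\lambda}.$$
To a small \emph{scale} $s$ we attach the time scale $m=\log(1/s)$ and the numbers
$$n(s):=K\log(1/s),\qquad a(s):=\frac{\log(1/s)}{10\lambda},\qquad\rho(s):=s^{1+\epsilon}.$$
Thus tame means at most $s^{-o(1)}$.

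\begin{lem}\label{exist}
The set $\Crit$ is non-empty, and $\mu(\Crit)=0$.
\end{lem}

\begin{proof}
If $\Crit$ is empty, then the cocycle $DF/|\Jac F|^{1/2}$ is uniformly hyperbolic over $\Lambda$ \cite[Theorem 1.2]{DFLY}. So $\Lambda$ has a dominated splitting. By \cite[Theorem B]{PS}, a compact invariant set of a $C^2$ surface diffeomorphism with a dominated splitting and no periodic points is the union of a hyperbolic set and finitely many circles. Our minimal set is not hyperbolic, since it has a zero exponent. It is not a finite union of circles, since it meets arbitrarily many disjoint pieces. The second claim follows from \eqref{eq.crit}, because $j^{-1}\log\|DF^j\|\to0$ in measure.
\end{proof}

\begin{defn}
A \emph{critical segment of scale $s$} is a segment $I=z+[s,2s]e$ such that, with $n=n(s)$:
\begin{itemize}
\item $z\in\Lambda$ is $a(s)$-critical;
\item $\|DF^{2n}(z_{-n})\|\le s^{1-3\gamma}$;
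\item $e$ is a unit vector in the center direction of the window $[-n,0]$ of $z$.
\end{itemize}
An arc of length at least $s^{1+\epsilon/2}$ is \emph{sparse at level $\ell$} if its $5\rho(s)$-neighborhood meets at most $s^{-\epsilon/4}$ of the sets $\Lambda^\ell_i$.
\end{defn}

The time $0$ is singular for $z$ by \eqref{eq.crit}, so the center direction is defined. A point of $\Crit$ has critical segments of every small scale, on both sides.

The next proposition says that either a critical segment has room for a perturbation, or it yields a suitable pair of points at a lower level.

\begin{prop}\label{select}
To each critical segment $I$ of small scale $s$ one can attach $\ell(I)\in\bbN\cup\{\infty\}$ with the following properties, where $n=n(s)$.
\begin{enumerate}[i)]
\item Some subsegment of $I$ is sparse at every finite level $\ell\le\ell(I)$.
\item If $\ell=\ell(I)<\infty$, then there are $x,y\in\Lambda\cap B(z,10s)$ in different children of a piece of level $\ell$ such that:
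\begin{itemize}
\item the time $0$ is singular for $x$, and $|x_{-n}-y_{-n}|\le2s^{\epsilon/10}$;
\item the center direction at $x$ is contracted by $DF^n(x)$ by a factor at most $s^{1-3\gamma-o(1)}$;
\item $y$ is within $s^{10}$ of the center curve of $x$, and the part of that curve between $x$ and $y$ contains an arc that is sparse at level $\ell$.
\end{itemize}
\end{enumerate}
\end{prop}

\begin{proof}
Put $X:=\Lambda\cap B(z,10s)$ and $\rho:=\rho(s)$. Use coordinates centered at $z$: the \emph{abscissa} along $e$, and the \emph{height} orthogonal to $e$.

\emph{All points of $X$ are nearly critical.} Let $w\in X$ and $n':=(1-\epsilon)\log(1/s)/\lambda$. By \eqref{eq.subexp}, backward iteration expands by at most $e^{\lambda n'+o(m)}$ over this time. So $|w_{-n'}-z_{-n'}|\le s^{\epsilon-o(1)}$, and the windows $[-n',0]$ and $[0,n]$ of $w$ are regular. Apply Lemma~\ref{window}\,ii) at $z_{-n'}$. It shows that the center direction at $w$ is within $s^{1-\epsilon-o(1)}$ of $e$. Also $DF^n(w)=DF^n(z)+O(s^{1-o(1)})$. So $DF^n(w)$ contracts the center direction by a factor at most $s^{1-3\gamma-o(1)}$. By Lemma~\ref{singular}, the time $0$ is singular for $w$, and its window $[-n,0]$ is regular.

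\emph{Sheets.} Partition the plane into squares of side $s^{\epsilon/10}$. Group the points $w\in X$ according to the square containing $w_{-n}$, and call the groups \emph{sheets}. Their number $N$ is $O(s^{-\epsilon/5})$. By Lemma~\ref{window}\,ii), each sheet lies within $s^{10}$ of the center curve of any of its points. In $B(z,10s)$ this curve is a graph of slope at most $s^{1-2\epsilon}$. So the height varies by less than $\rho$ on each sheet.

Since $N\rho\ll s$, there is $H\in[s,2s]$ such that no point of $X$ has height within $10\rho$ of $\pm H$. Discard the sheets whose heights lie outside $[-H,H]$.

The abscissas of each remaining sheet have an interval as closed convex hull. The endpoints of these intervals cut $[s,2s]$ into at most $2N+1$ parts. Let $Z$ be the longest part, so that $|Z|\ge s^{1+\epsilon/4}$. Each hull either contains $Z$ or misses its interior. In the first case, call the sheet \emph{spanning}. Every point of $\Lambda$ in $\operatorname{int}Z\times[-H,H]$ belongs to a spanning sheet.

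\emph{The level.} Let $\ell(I)$ be the supremum of the levels at which every spanning sheet lies in a single piece. For finite $\ell\le\ell(I)$, the set $\Lambda\cap(\operatorname{int}Z\times[-H,H])$ is covered by $N\le s^{-\epsilon/4}$ pieces of level $\ell$. This proves i).

If $\ell=\ell(I)<\infty$, then some spanning sheet meets both children of its piece. Take two points of the sheet whose abscissas are nearly extreme. If they lie in the same child, replace one of them by a point of the sheet in the other child. With the right choice, the resulting points $x,y$ have abscissas that enclose at least a third of $Z$. The arc of the center curve above this third, shortened by $10\rho$ at both ends, is sparse at level $\ell$.
\end{proof}

\section{Creation of a Horseshoe}\label{sec.horse}

In this section we prove Theorem B. The perturbation depends on a threshold $s_*$, and it will tend to zero in $C^r$ as $s_*\to0$.

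\subsection{Choice of constants}

By \eqref{eq.crit} there are $j_0,c_0>0$, depending only on $F$, such that every point $q$ within $30s$ of an $a(s)$-critical point satisfies
\begin{equation}\label{eq.near}
\|DF^{2j}(F^{-j}(q))\|\le e^{-\lambda j/3}\qquad\text{for }j_0\le j\le c_0\log(1/s).
\end{equation}
Put $c_1:=\min\{1,c_0\lambda/5\}$, and fix
$$\kappa\le\min\Big\{\frac{\lambda}{1000},\ \frac{\epsilon}{200K},\ \frac{\lambda c_1}{20}\Big\}.$$
Fix $L$ so that $\mu(P_L)>1-10^{-4}$ and Lemma~\ref{pliss} holds with $\sigma=10^{-4}$. Let $i_1$ be a large integer, depending on $L$.

Call a piece of level $n_0$ \emph{good} if its diameter is less than $\delta_L$, and it and the next $i_1$ pieces are disjoint from $\Crit$. Since $\Crit$ is compact and $\mu$-null, we can fix $n_0$ so that $99\%$ of the pieces are good. The pieces of level $n_0$ remain trapping for all maps that are $C^0$-close to $F$.

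\begin{lem}\label{early}
Let $s\le s_*$, with $s_*$ small. Let $z$ be an $(L,N)$-Pliss point in a good piece, and let $q\in T_N(z)$ lie in the same piece. If
$$0\le i\le\min\{N/2,\ 5\lambda^{-1}\log(1/s)\},$$
then $F^i(q)$ is not within $30s$ of an $a(s)$-critical point.
\end{lem}

\begin{proof}
For $i\le i_1$ this follows from goodness, since $a(s)$-critical points converge to $\Crit$ as $s\to0$. Let $i>i_1$, and suppose that the claim fails. Apply \eqref{eq.near} with $j=c_1i$. It gives $\|DF^{i+j}(q)\|\le Ce^{\kappa i-\lambda c_1i/3}$. By Proposition~\ref{walls}\,ii), the same norm is at least $(CL)^{-1}e^{-2\kappa i}$. This is a contradiction when $i_1$ is large.
\end{proof}

\subsection{The initial pair}

Let $\ell_*$ be the minimum of $\ell(I)$ over all critical segments of scale at most $s_*$. We choose a level $\ell\le\ell_*$, and points $x,y\in\Lambda$ in different children of a piece of level $\ell$.

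\emph{Case 1: $\ell_*<\infty$.} Take a segment $I$ that realizes the minimum, and let $s$ be its scale. Put $\ell:=\ell_*$ and $n:=n(s)$, and take $x,y$ from Proposition~\ref{select}\,ii).

\emph{Case 2: $\ell_*=\infty$.} Take $x\in\Crit$, and let $y\ne x$ be a point of its orbit at a distance $d<s_*^2$ from $x$. Let $\ell$ be the last level at which $x$ and $y$ share a piece, and put $n:=n(d)$. The scale $s$ will be $d^{1+\epsilon}$ or $d^{1/2}$.

In both cases $\ell\to\infty$ as $s_*\to0$. Put $R:=R_\ell$. By Proposition~\ref{gap}, $\log(1/s)=o(R)$.

The window $[-n,0]$ of $x$ is regular. By Lemma~\ref{pliss}, there is $n_*\in[n/4,n/2]$ such that $x_{-n_*}$ is $(L,n_*)$-Pliss and lies in a good piece $D_*$. This piece also contains $y_{-n_*}$. The tube $T_{n_*}(x_{-n_*})$ has radius at least $s^{\epsilon/20}$. Call the integral curves of $e_{n_*}$ in its core \emph{leaves}. They cross $D_*$, and $F^{n_*}$ maps each of them to within $s^{100}$ of a point of the center curve of $x$.

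In Case 1, the point $y_{-n_*}$ lies on a leaf. Let $\Gamma_0$ be the sparse arc given by Proposition~\ref{select}\,ii).

In Case 2, suppose first that $y_{-n_*}$ lies on a leaf passing within $d^{1/4}$ of $x_{-n_*}$. Then $y$ is within $d^{10}$ of the center curve of $x$, and we put $s:=d^{1+\epsilon}$. Otherwise we put $s:=d^{1/2}$. Either way, the leaves that separate $x_{-n_*}$ from $y_{-n_*}$ are mapped along an arc of the center curve that starts at $x$ and has length at least $3s$. Take the critical segment of scale $s$ at $x$ on that side. Let $\Gamma_0$ be a subsegment of it that is sparse at level $\ell$.

A path is \emph{admissible} if it lies in $D_*$ and its endpoints are within $e^{-\lambda R/2000}$ of $x_{-n_*}$ and $y_{-n_*}$. Such a path crosses all the leaves that separate its endpoints. So in both cases we have:
\begin{enumerate}[(I)]
\item Every admissible path has a subpath whose image under $F^{n_*}$ runs from one end of $\Gamma_0$ to the other, up to an error $s^{2-\epsilon}$. This subpath lies within $s^{1-o(1)}$ of the wall of $x_{-n_*}$.
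\item For $q\in\Gamma_0\cup\{y\}$, we have $|q-x|\le s^{1-\epsilon}$ and $|DF^{n(s)}(x)(q-x)|\le s^{2-3\gamma-o(1)}$.
\end{enumerate}

\subsection{Reference orbits}\label{subsec.ref}

Choose $t\in[R/4,R/2]$ with the following properties:
\begin{itemize}
\item the piece of level $n_0$ containing $x_t$ is good;
\item the piece of level $\ell$ containing $x_t$ is $4$-ordered;
\item $x_{t-kR}$ and $y_{t-kR}$ are $(L,R/1000)$-Pliss for $1\le k\le16$.
\end{itemize}
For the last property, divide the window $[-16R,R]$ of each point into two regular windows and apply Lemma~\ref{pliss}. Together, the three conditions exclude fewer than $R/10$ values of $t$.

Let $Q_1,\dots,Q_{16}$ and $W_1,\dots,W_{16}$ be the subpieces and walls of the ordered piece. The map $F^R$ permutes the $Q_j$ cyclically. Each child is connected and avoids the walls of the other child. So the children contain $Q_1,\dots,Q_8$ and $Q_9,\dots,Q_{16}$ respectively. We make four choices.
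\begin{itemize}
\item $0\le k_1\le15$ is such that $x_{t+k_1R}\in Q_1$. Then $y_{t+k_1R}$ lies in the right child.
\item $1\le k_2\le16$ is such that $y_{t+(k_1+k_2)R}\in Q_{16}$. This number is even.
\item $2\le j_*\le8$ is such that $F^{k_2R}(Q_{j_*})\subset Q_1\cup Q_2$. There are two such indices in the left child, so one of them differs from $1$. Let $p\in P_L$ be the point that defines $W_{j_*}$.
\item $1\le k_3\le16$ is such that $x_{t-k_3R}$ and $y_{t-k_3R}$ both lie in $Q_4\cup\dots\cup Q_{14}$. At most ten values are excluded.
\end{itemize}
The \emph{reference set} is
$$\cZ:=\{x_i,y_i:|i|\le40R\}\cup\{p_i:0\le i\le20R\}.$$
It has at most $200$ points in each piece of level $\ell$.

\subsection{The perturbation}

Consider an arc of scale $s'$ that is sparse at level $\ell$, and put $\rho:=\rho(s')$. There are at least $cs'^{-\epsilon/2}$ disjoint balls of radius $3\rho$ centered on the arc, and only $O(s'^{-\epsilon/4})$ of them meet $\cZ$. So we can choose one or two balls $B=B(q,\rho)$, centered on the arc, whose triples $3B$ are disjoint from $\cZ$ and from each other.

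Let $e$ be tangent to the arc at $q$, and let $h$ be a unit vector. A \emph{fold of scale $s'$ in the direction $h$} is a map
$$\Phi_B(u)=u+s'^{\,2-4\gamma}\,\chi\Big(\frac{u-q}{\rho}\Big)h.$$
Here $\chi$ is a fixed bump function, up to rotation, that is supported in the unit disk and equals $\pm1$ near $\pm e/2$. We have
\begin{equation}\label{eq.small}
\|\Phi_B-\operatorname{Id}\|_{C^r}\le Cs'^{\,2-4\gamma-(1+\epsilon)r}\le s'^{\,\gamma}.
\end{equation}

Put $\sigma_k:=s^{100^k}$ and $T_k:=n(\sigma_k)$. Let $k_*$ be the largest $k$ with $T_k\le R/1000$. We define times $t_1<t_2<\dots<t_{k_*+1}$ and folds, in steps $0,\dots,k_*$. At each $t_k$ we ensure that
\begin{equation}\label{eq.check}
\text{the window }[t_k-T_{k-1},\,t_k+T_{k-1}/2]\text{ is regular for both }x\text{ and }y.
\end{equation}
In each step the regularity comes directly from Lemma~\ref{singular}, so the terms $o(m)$ do not accumulate.

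\emph{Step $0$.} Place two folds of scale $s$, on balls $B_0$ and $B_1$ centered on $\Gamma_0$. Their direction is the one most expanded by $DF^{T_0}(x)$. We say that they are \emph{attached to time $0$}. Put $t_1:=T_0$. Then \eqref{eq.check} holds, since the time $0$ is singular for $x$ and $y$ is negligibly close to $x$.

\emph{Step $k\ge1$.} For $z\in\{x,y\}$, divide $[t_k-T_{k-1},t_k+12T_k]$ into two regular windows at a time $\tau_z$. Choose $t_{k+1}=t_k+2jT_k$, with $1\le j\le5$, so that $(t_{k+1}-\frac32T_k,\,t_{k+1}+\frac12T_k)$ contains neither $\tau_x$ nor $\tau_y$. This gives \eqref{eq.check} at $t_{k+1}$.

Put $\sigma^x_k:=\sigma_k$ and $\sigma^y_k:=\sigma_k^{10}$. Fix $z$, and write $s':=(\sigma^z_k)^{1+\epsilon}$. Let $e^z_k$ be a unit vector in the center direction of the window $[t_k-T_{k-1},t_k]$ of $z$. If
\begin{equation}\label{eq.nofold}
|DF^{t_{k+1}-t_k}(z_{t_k})e^z_k|\ge s'^{\,1-2\gamma},
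\end{equation}
then we place no fold for $z$.

Otherwise the window $[t_k-T_{k-1},t_{k+1}]$ is not regular. By \eqref{eq.check} and Lemma~\ref{window}\,i),
$$t_k+\tfrac13T_{k-1}\le\tau_z\le t_{k+1}-\tfrac32T_k.$$
At time $\tau_z$ the image of $e^z_k$ has substantial length and points in the center direction, up to an angle $s'^{10}$. By Lemma~\ref{singular}\,iii), we can move $\tau_z$ by $o(T_k)$ so that $z_{\tau_z}$ is $a(s')$-critical. This move changes norms and angles by tame factors. So $z_{\tau_z}$ carries a critical segment of scale $s'$.

Since $s'\le s_*$ and $\ell\le\ell_*$, this segment contains a subsegment that is sparse at level $\ell$. Place a fold of scale $s'$ on it, in the direction most expanded by $DF^{t_{k+1}-\tau_z}(z_{\tau_z})$. It is \emph{attached to time $\tau_z$}.

\smallskip
The supports of the folds are pairwise disjoint. Indeed, apart from $B_0$ and $B_1$, any two scales differ by at least a tenth power. The smaller fold lies very close to a point of $\cZ$, while the triple of the larger ball avoids $\cZ$. Let $\Phi$ be the composition of all the folds, and put
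$$G:=F\circ\Phi.$$
By \eqref{eq.small}, $G\to F$ in $C^r$ as $s_*\to0$. Every fold of scale $s'$ lies within $20s'$ of an $a(s')$-critical point, and has $s'\ge\sigma_{k_*}^{11}$. Also $t_{k_*+1}<R/4$.

\subsection{Following the pair}

An \emph{arm for $z$ at step $k$} is a path that stays within $\sigma^{2-\epsilon}$ of the segment $z_{t_k}+[-\sigma,\sigma]e^z_k$ and joins its two ends up to the same error. Here $\sigma=\sigma^z_k$.

\begin{lem}\label{follow}
Let $i\in\{0,1\}$. Every admissible path has a subpath $\beta$ with $G^{n_*}(\beta)\subset2B_i$ and the following property. For $z\in\{x,y\}$ and $1\le k\le k_*+1$, the image under $G^{n_*+t_k}$ of some subpath of $\beta$ is an arm for $z$ at step $k$.
\end{lem}

\begin{proof}
\emph{Arrival at $\Gamma_0$.} Follow the subpath from (I) during its first $n_*$ iterates. The folds of steps $k\ge1$ move points by at most $s^{100}$, so their total effect is at most $s^{99}$. The balls $B_0$ and $B_1$ are not met during the first $5\lambda^{-1}\log(1/s)$ iterates, by Lemma~\ref{early}. After that, the subpath is within $s^{1-o(1)}$ of the orbit of $x$. By \eqref{eq.gap}, it does not meet these balls before time $0$. So (I) also holds for $G$, with error $2s^{2-\epsilon}$. Let $\beta$ be a subpath whose image crosses $B_i$ and stays in $2B_i$.

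\emph{Which folds act during step $k$.} Let $k\geq1$ and $\sigma=\sigma^z_k$. We follow points that stay within $\sigma^{1-o(1)}$ of the orbit of $z$ during $[t_k,t_{k+1}]$.
\begin{itemize}
\item They miss the folds of larger scale, because the triples of those balls avoid $\cZ$.
\item By \eqref{eq.gap}, they can meet the fold placed for $z$ at this step only at time $\tau_z$.
\item The folds of smaller scale move them by at most $\sigma^{10}$.
\item During the \emph{last window} $[t_{k+1}-T_k,t_{k+1}]$, they miss the folds of steps $k$ and $k+1$. Indeed, those folds are attached to times outside this window, and \eqref{eq.gap} applies. The folds of later steps move them by at most $\sigma_k^{10^4}$.
\end{itemize}
The same holds at step $0$, for points that follow $x$, once the fold on $B_i$ has acted at time $0$.

\emph{How an arm is produced.} The last window is regular. By Lemma~\ref{window}\,ii), the path we follow arrives at time $t_{k+1}$ within $\sigma_k^{9000}$ of the center curve of $z$. This curve has tame curvature, and $\sigma^z_{k+1}\ge\sigma_k^{1000}$. So the path contains an arm at step $k+1$, provided that it has points on both sides of $z_{t_{k+1}}$ at distances larger than $2\sigma^z_{k+1}$. We check this using the estimate
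\begin{equation}\label{eq.taylor}
F^j(z+v)=z_j+DF^j(z)v+O\big(|v|^2e^{o(m)}\big).
\end{equation}

\emph{Step $0$.} The fold moves two points of $G^{n_*}(\beta)$ by $\pm s^{2-4\gamma}h$. Put $v:=s^{2-4\gamma}DF^{t_1}(x)h$, so that $|v|=s^{2-4\gamma+o(1)}$. By (II) and \eqref{eq.taylor}, these two points arrive at
$$x_{t_1}\pm v+O(s^{2-3\gamma-o(1)}).$$
For the same reason, $y_{t_1}=x_{t_1}+O(s^{2-3\gamma-o(1)})$. So we obtain arms for both $x$ and $y$ at step $1$.

\emph{Step $k\ge1$.} Start with an arm for $z$. If \eqref{eq.nofold} holds, then its endpoints arrive at
$$z_{t_{k+1}}\pm v+O(\sigma^{2-\epsilon-o(1)}),\qquad\text{where }|v|\ge\sigma s'^{\,1-2\gamma}\ge\sigma^{2-\gamma}.$$
So they lie on opposite sides of $z_{t_{k+1}}$, as required.

Suppose that \eqref{eq.nofold} fails. At time $\tau_z$, the arm lies within $\sigma^{2-\epsilon-o(1)}$ of the line through $z_{\tau_z}$ in the center direction. It extends to a distance $\sigma^{1+o(1)}>3s'$ on both sides. So it crosses the fold, which moves two of its points by $\pm s'^{\,2-4\gamma}h$. Without the fold, these points would arrive within $s'^{\,2-2\gamma-o(1)}$ of $z_{t_{k+1}}$. With it, they are displaced in opposite directions by $s'^{\,2-4\gamma+o(1)}$. This completes the induction.
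\end{proof}

\subsection{Closing the loop}

Put $N:=(k_1+k_2+k_3)R$.

\begin{prop}\label{loop}
For $i\in\{0,1\}$, every admissible path has a subpath whose image under $G^{n_*}$ lies in $2B_i$ and whose image under $G^N$ is admissible.
\end{prop}

\begin{proof}
We now use the time scale $R$. All iterates of the path stay in the pieces of level $n_0$.

Take one point in each of the two final arms given by Lemma~\ref{follow}, and keep the subpath of $\beta$ between them. Its endpoints are within $2\sigma_{k_*+1}$ of $x_{t_{k_*+1}}$ and $y_{t_{k_*+1}}$. This distance is negligible. It stays smaller than the radius of every fold, even after multiplication by a tame factor. So the endpoints follow the orbits of $x$ and $y$, without meeting any fold, for as long as these orbits stay in $\cZ$.

We need the same fact for points on walls. Let $q$ lie in a good piece, on the wall of $p$, of $x_{t-k_3R}$ or of $y_{t-k_3R}$. Consider a fold of scale $s'$. The orbit of $q$ avoids it during the first $5\lambda^{-1}\log(1/s')\le R/2000$ iterates, by Lemma~\ref{early}. Afterwards the orbit is within $s'^{\,4}$ of the corresponding reference orbit, so it still avoids the fold. Hence the orbits of $q$ under $F$ and under $G$ coincide for as long as the reference orbit stays in $\cZ$.

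By Proposition~\ref{gap}, a point of $\Lambda\cap Q_j$ is at a substantial distance from $W_{j'}$ when $j'\ne j$. So a negligible error does not move it to the other side of that wall.

At time $t+k_1R$, the path lies in a good piece and joins a point near $\Lambda\cap Q_1$ to a point near $y_{t+k_1R}$. So it crosses $W_{j_*}$. Keep the subpath from a crossing point to the second endpoint.

After $k_2R$ more iterates, its endpoints are negligibly close to $\Lambda\cap(Q_1\cup Q_2)$ and to $\Lambda\cap Q_{16}$. So they lie to the left of $W_3$ and to the right of $W_{15}$.

Consider the walls $W_{R/1000}(x_{t-k_3R})$ and $W_{R/1000}(y_{t-k_3R})$. By Proposition~\ref{gap} they are disjoint from $W_3$ and $W_{15}$. They pass through $Q_4\cup\dots\cup Q_{14}$, so they lie between $W_3$ and $W_{15}$. The path therefore meets both of them. Keep a subpath that joins them.

After $k_3R-t-n_*$ more iterates, this subpath lies in $D_*$. Its endpoints are within $e^{-0.9\lambda R/1000+o(R)}$ of $x_{-n_*}$ and $y_{-n_*}$. So it is admissible, and the total number of iterates is $N$.
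\end{proof}

\begin{proof}[Proof of Theorem B]
Admissible paths exist, since $D_*$ is a disk. By Proposition~\ref{loop} and induction, for every word $i_0\dots i_{j-1}$ in $\{0,1\}$ there is a point $q$ such that
$$G^{n_*+lN}(q)\in2B_{i_l}\qquad\text{for }0\le l<j.$$
The balls $2B_0$ and $2B_1$ are at a positive distance from each other. So $G$ has entropy at least $(\log2)/N$. Finally, $G\to F$ in $C^r$ as $s_*\to0$.
\end{proof}

\subsection{The proof of the Main Theorem}

Let $F\in\cU$. After a $C^2$-small perturbation, $F$ is smooth. By Theorem A, after a further perturbation inside $\cU$, it is $C^3$ and all its cascades are weakly regular. There are three cases.

If $F$ has positive entropy, then it has a transverse homoclinic orbit \cite{Ka}.

If $F$ has a cascade, then by Theorem B it is a $C^r$-limit of $C^3$-maps with positive entropy. These have transverse homoclinic orbits, again by \cite{Ka}.

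Otherwise, by Theorem~\ref{cpt}, $F$ and all nearby maps are generalized Morse--Smale. Take a nearby Kupka--Smale map. Its limit set consists of finitely many hyperbolic periodic orbits. There is no cycle among them, since a transverse cycle would give positive entropy. So its non-wandering set equals its limit set, and the map is Morse--Smale. \qed

\appendix

\section{Quantitative Pesin Theory}\label{sec.pesin}

\begin{proof}[Proof of Proposition~\ref{walls}]
Constants may depend on $L$. All orbits below stay in the neighborhood where \eqref{eq.subexp} holds.

Let $i$ be large, and suppose that $\|DF^i(y)\|\ge ce^{-\kappa i}$. Then $e_i(y)$ and $e_{i+1}(y)$ are defined, and
\begin{equation}\label{eq.angle}
\measuredangle(e_i,e_{i+1})\le\frac{C|\Jac F^i|}{\|DF^i\|^2}\le Ce^{-0.99\lambda i}.
\end{equation}
The first two derivatives of $e_i$ and $e_{i+1}$ are at most $Ce^{4\kappa i}$.

\emph{Comparison of nearby orbits.} We claim that there is $\zeta>0$ such that, for $i\le N$,
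\begin{equation}\label{eq.compare}
|y_j-x_j|\le\zeta e^{-8\kappa j}\ \text{ for all }j\le i\quad\Longrightarrow\quad\|DF^i(y)\|\ge c\|DF^i(x)\|.
\end{equation}
Let $h$ be a unit vector orthogonal to $e_N(x)$. Put $w_j:=DF^j(x)h$ and $w'_j:=DF^j(y)h$. By \eqref{eq.angle}, $|w_j|\ge c\|DF^j(x)\|$. As long as $\frac12\le|w'_j|/|w_j|\le2$, we have
$$|w_{j+1}\wedge w'_{j+1}|\le|\Jac F(x_j)|\,|w_j\wedge w'_j|+C\zeta e^{-6\kappa j}.$$
So $|w_j\wedge w'_j|\le C\zeta e^{-6\kappa j}$, and the angle between $w_j$ and $w'_j$ is at most $C\zeta e^{-4\kappa j}$. Hence $\log(|w'_j|/|w_j|)$ changes by at most $C\zeta e^{-4\kappa j}$ at step $j$. For small $\zeta$, the ratio therefore stays in $[\frac12,2]$. This proves \eqref{eq.compare}.

\emph{Construction of the walls.} Fix $i_0$ large, and then $\delta_L$ small. We construct $W_i=W_i(x)$ and nested tubes $T_i=T_i(x)$ by induction on $i\ge i_0$, so that
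\begin{equation}\label{eq.contract}
|DF^j(y)e_i(y)|\le Ce^{-0.9\lambda j}\qquad\text{for }y\in T_i\text{ and }j\le i.
\end{equation}
The case $i=i_0$ holds by continuity.

Suppose that $T_i$ has been constructed, with $i<N$. For $y\in T_i$ and $j\le i+1$, we get
$$|y_j-x_j|\le C\delta_Le^{-0.9\lambda j}+Ce^{\kappa j-10\kappa i}\le\zeta e^{-8\kappa j}.$$
So \eqref{eq.compare} and \eqref{eq.angle} hold on $T_i$. Interpolating between \eqref{eq.angle} and the bound on second derivatives, we see that $e_{i+1}-e_i$ has $C^1$-norm at most $Ce^{-0.4\lambda i}$. These bounds are summable, so the fields $e_i$ are uniformly Lipschitz.

By Gronwall's inequality, $W_{i+1}$ exists and is $Ce^{-0.9\lambda i}$-close to $W_i$. So $T_{i+1}\subset T_i$. Estimate \eqref{eq.contract} for $i+1$ follows from \eqref{eq.angle} and
$$|DF^je_{i+1}|\le|DF^je_j|+\|DF^j\|\,\measuredangle(e_j,e_{i+1}).$$
This proves i), ii) and iii). For iv), all the fields are within a small angle of $e_{i_0}$, which is nearly constant on balls of radius $200\delta_L$.
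\end{proof}

\begin{proof}[Proof of Lemma~\ref{pliss}]
Put $\kappa':=\kappa\sigma/2$, and let $L$ be at least the constant in \eqref{eq.subexp} for $\kappa'$. Put $w_t:=DF^t(x)h$, where $h$ is the unit vector most expanded by $DF^n(x)$.

If $x_t$ is not $(L,n-t)$-Pliss, then $|w_{t+i}|<L^{-1}e^{-\kappa i}|w_t|$ for some $i\le n-t$. Going from left to right, cover all such times by disjoint intervals $[t,t+i)$ of this kind. Let $b$ be their total length. On a complementary interval of length $i$, the vector grows by a factor at most $Le^{\kappa'i}$. Multiplying these bounds gives
$$e^{-o(n)}\le|w_n|\le Le^{\kappa'n-\kappa b}.$$
So $b\le\sigma n$ for large $n$.
\end{proof}

\end{document}
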